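# Noetherian Hopf algebras of polynomial growth: the Gorenstein property and faithful flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a noetherian Hopf algebra of finite Gelfand–Kirillov dimension over any field. We prove that $H$ is faithfully flat over every Hopf subalgebra and flat over every one-sided coideal subalgebra. If the algebra $H$ has a finite-dimensional filtration with noetherian associated graded ring, we prove that $H$ is Artin–Schelter Gorenstein, of injective dimension at most $\operatorname{GKdim}H$. This answers the Brown–Goodearl question for these algebras. Both results follow from a tiling theorem for finite-dimensional coideals.

## 1. Introduction

A finite-dimensional Hopf algebra has a bijective antipode, has a one-dimensional space of integrals, and is free over its Hopf subalgebras. It is a basic problem to find which finiteness conditions preserve these facts. Beattie, Iovanov and Raianu [BIR] proved that the antipode of a co-Frobenius dual quasi-Hopf algebra is bijective. Sciandra [Sc] recently proved the same for noetherian Hopf algebras, settling a conjecture of Skryabin. We study the noetherian versions of the other two facts.

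**Integrals.** A noetherian Hopf algebra $H$ over a field $k$ is *AS-Gorenstein* if, on each side, it has finite injective dimension $g$, and $\operatorname{Ext}^i_H(k,H)$ is zero for $i\ne g$ and one-dimensional for $i=g$. This line is the homological integral of [LWZ1]. The Brown–Goodearl question [BG, Br] asks whether every noetherian Hopf algebra is AS-Gorenstein. Apart from explicit families, the known cases are the following (see [Br, §3]):

- PI Hopf algebras [WZ, HTWZ];
- Hopf algebras of finite GK dimension, over an algebraically closed field of characteristic zero, that are connected [Zh] or connected graded [BGZ];
- Hopf algebras with a filtration whose associated graded ring is connected and noetherian, and has a homogeneous normal element of positive degree in every non-simple graded prime factor [LWZ2].

The last condition forces finite GK dimension. We show that finite GK dimension can replace the assumption on normal elements.

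An affine algebra $H$, with standard filtration $H_n$, has *linear degree bounds* if for every left submodule $K\subseteq H^b$ there are a finite-dimensional $K'\subseteq K$ and an integer $C$ with
$$K\cap (H_n)^{\oplus b}\subseteq H_{Cn}K'\qquad(n\ge1).$$
This condition does not depend on the choice of generators.

**Theorem A.** *Let $H$ be a Hopf algebra over any field, with $d=\operatorname{GKdim}H<\infty$. Suppose that $H$ has an exhaustive algebra filtration by finite-dimensional subspaces whose associated graded ring is left noetherian. More generally, suppose that $H$ is noetherian and has linear degree bounds.*

1. *For every finitely generated left module $M$, we have $\operatorname{Ext}^i_H(M,H)=0$ for $i>d$, and*
$$\operatorname{GKdim}\operatorname{Ext}^i_H(M,H)\le\min\{\operatorname{GKdim}M,\ d-i\}\qquad(0\le i\le d).$$
2. *$H$ is AS-Gorenstein, and $\operatorname{injdim}H\le d$.*

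The filtration need not be compatible with the coproduct.

**Flatness.** Montgomery [Mo, Question 3.5.4] asked whether a Hopf algebra is faithfully flat over its Hopf subalgebras. This is classical in the commutative, cocommutative and pointed cases, and it holds in the cosemisimple case [Ch]. It fails in general [Sch], even with bijective antipodes [Sk2].

For noetherian $H$, Skryabin [Sk1] proved it when $H$ is residually finite-dimensional and the subalgebra is noetherian. It also holds for noetherian PI Hopf algebras [Sk1; HTWZ, Corollary 3.3]. Our second theorem assumes nothing about representations, filtrations or the subalgebra.

**Theorem B.** *Let $H$ be a noetherian Hopf algebra of finite GK dimension or, more generally, one whose affine subalgebras have subexponential growth. Then $H$ is left and right flat over every left or right coideal subalgebra. It is left and right faithfully flat over every Hopf subalgebra. In particular, every Hopf subalgebra of $H$ is noetherian.*

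**Method.** Call a sequence of nonzero finite-dimensional subspaces $W_\alpha$ of an $H$-module *Følner* if $\dim DW_\alpha/\dim W_\alpha\to1$ for every finite-dimensional subspace $D\subseteq H$ containing $1$.

**Theorem C (tiling).** *Let $H$ be as in Theorem B, and let $F\neq0$ be a finite-dimensional right coideal. There are a module $Z=\bigoplus_\alpha Z_\alpha$ and subspaces $Y_\alpha\subseteq Z_\alpha$ such that the action maps $F\otimes Y_\alpha\to Z$ are injective and $(FY_\alpha)$ is Følner.*

The idea of tiling comes from Ornstein–Weiss [OW] and its linear version by Elek [El]. Here a single arbitrary coideal tiles exactly. Section 5 is modelled on the use of nets and coverings in coarse geometry, where polynomial growth bounds asymptotic dimension [Pa].

Section 3 also yields an uncertainty inequality of the kind studied by Koppinen [Ko], and GK-homogeneity, which is the subject of the recent preprint [GH]. We claim no priority for these two by-products.

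We do not settle the Brown–Goodearl question in full. In particular, we do not know whether finite GK dimension implies linear degree bounds for noetherian Hopf algebras. That hypothesis is used only in Lemma 5.2. We also make no claim about the Auslander or Cohen–Macaulay conditions.

## 2. Conventions and quoted results

We use the following results.

**(R1)** A left or right noetherian Hopf algebra has bijective antipode, and so is noetherian on both sides [Sc, Theorem 6.1].

**(R2)** A noetherian Hopf algebra whose affine subalgebras have subexponential growth is affine [HTWZ, Corollary 0.3].

**(R3)** Let $V,V'$ be finite-dimensional, and let $\mathcal X\subseteq\operatorname{Hom}_k(V,V')$ be a subspace with $\dim\mathcal XU\ge\dim U$ for all subspaces $U\subseteq V$. Then, for some $t\geq 1$, the space $\mathcal X\otimes M_t(k)$ contains an injective map $V^t\to V'^t$.

This is the full-rank case of the min–max formula for noncommutative rank [FR, IQS]. The rectangular case follows from the square case by adding zero columns. The result also holds over finite fields. Indeed, the hypothesis passes to $\bar k$, because the largest subspace maximizing $\dim U-\dim\mathcal XU$ is Galois stable, and every finite extension of $k$ embeds in a matrix algebra over $k$.

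**(R4)** Let $R$ be a noetherian ring with prime radical $\mathfrak n$. Goldie's reduced rank $\rho$ is an additive function from finitely generated right $R$-modules to nonnegative integers. It vanishes on $X$ exactly when each element of $X$ is killed by an element regular modulo $\mathfrak n$. For an ideal $J\subseteq\mathfrak n$, an $R/J$-module has the same reduced rank over $R/J$ as over $R$. See [MR, §4.1].

From now on $H$ is as in Theorem B. Thus $H$ is affine and its antipode $S$ is bijective. Write $\Delta h=h_1\otimes h_2$ and $X^+=X\cap\ker\varepsilon$. A right coideal is a subspace $F$ with $\Delta F\subseteq F\otimes H$. A nonzero right coideal contains an element of counit $1$.

Fix a finite-dimensional subcoalgebra that contains $1$ and generates $H$. Let $H_n$ be its $n$th power and put $\gamma(n)=\dim H_n$. Each $H_n$ is a subcoalgebra. Fix an integer $c\geq1$ with $S^{\pm1}(H_n)\subseteq H_{cn}$ for all $n$.

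Modules are left modules unless stated otherwise, and tensor products carry the diagonal action. For any module $Z$, the modules $H\otimes Z$ and $Z\otimes H$ are free on the subspaces $1\otimes Z$ and $Z\otimes1$, with
$$h\otimes z=h_1\cdot(1\otimes S(h_2)z),\qquad z\otimes h=h_2\cdot(S^{-1}(h_1)z\otimes1).\tag{2.1}$$

Tensor powers of a Følner sequence are Følner. If $(W_\alpha)$ is Følner and $D\ni1$ is finite-dimensional, put
$$W_\alpha^{D}=\{z: Dz\subseteq W_\alpha\}.$$
This is the kernel of $W_\alpha\to\operatorname{Hom}_k(D,DW_\alpha/W_\alpha)$. Hence $\dim W_\alpha^D/\dim W_\alpha\to1$, and $(W_\alpha^D)$ is also Følner.

## 3. The tiling theorem

Consider a bilinear map $F\times W\to W'$ of finite-dimensional spaces, with $F\ne0$. Put
$$\mu(F,W)=\min_{0\ne F'\subseteq F}\frac{\dim F'W}{\dim F'}.$$
Call $F'$ *tight* if $\dim F'W=\mu(F,W)\dim F'$. Sums of tight subspaces are tight, because
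$$\dim(F'+F'')W+\dim(F'\cap F'')W\le\dim F'W+\dim F''W.$$
So there is a largest tight subspace $F_0$, and it is nonzero. This is the first step of the Harder–Narasimhan filtration.

**Lemma 3.1.** *Let $\mu=\mu(F,W)$. There are integers $a\ge1$ and $b=\mu a$, and an $a\times b$ matrix $(w_{lj})$ over $W$, such that*
$$F^b\to W'^a,\qquad (f^j)_j\mapsto\Big(\sum_jf^jw_{lj}\Big)_l$$
*is injective. Consequently, if $R$ is a noetherian $k$-algebra and $X\subseteq F\otimes R$ is a right $R$-submodule, then $XW\subseteq W'\otimes R$ satisfies $\rho(XW)\ge\mu\rho(X)$.*

*Proof.* Write $\mu=b/a$, and let $\mathcal X$ be the space of maps $F^b\to W'^a$ given by matrices over $W$. For $U\subseteq F^b$, let $F'$ be the span of all coordinates of its elements. Then $\mathcal XU=(F'W)^a$, so $\dim\mathcal XU\ge b\dim F'\ge\dim U$. Apply (R3) and replace $(a,b)$ by $(ta,tb)$. After tensoring with $R$, the resulting injection embeds $X^b$ in $(XW)^a$. ∎

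Let $\mathfrak n$ be the prime radical of $H$. Call an ideal $J\subseteq\mathfrak n$ *good* if every nonzero right ideal of $H/J$ has positive reduced rank. The same then holds for every nonzero submodule of a finitely generated free right $H/J$-module. The ideal $\mathfrak n$ is good.

**Lemma 3.2.** *Let $F,W$ be nonzero finite-dimensional right coideals, paired by multiplication. If $J$ is good, then the largest tight subspace $F_0\subseteq F$ satisfies*
$$\Delta F_0\subseteq F_0\otimes H+H\otimes J.$$

*Proof.* Put $\mu=\mu(F,W)$ and $R=H/J$. We may assume $F_0\ne F$. By maximality of $F_0$, the pairing $(F/F_0)\times W\to FW/F_0W$ has minimal ratio $\mu'>\mu$.

The map $h\otimes x\mapsto h_1\otimes h_2x$ is an automorphism of the right $R$-module $H\otimes R$, with inverse $h\otimes x\mapsto h_1\otimes S(h_2)x$. Both maps preserve $W\otimes R$, so $W\otimes R=\Delta(W)(1\otimes R)$.

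Let $X=\Delta(F_0)(1\otimes R)\subseteq F\otimes R$. It is free of rank $\dim F_0$. Also
$$XW=\Delta(F_0)(W\otimes R)=\Delta(F_0W)(1\otimes R)$$
is free of rank $\dim F_0W$. Hence $\rho(XW)=\mu\rho(X)$.

Put $X'=X\cap(F_0\otimes R)$, and let $X''$ be the image of $X$ in $(F/F_0)\otimes R$. The module $XW$ maps onto $X''W$, and the kernel contains $X'W$. By Lemma 3.1,
$$\mu\rho(X')+\mu\rho(X'')=\rho(XW)\ge\mu\rho(X')+\mu'\rho(X'').$$
So $\rho(X'')=0$. Since $J$ is good, $X''=0$, which is the assertion. ∎

Given a nonzero finite-dimensional right coideal $F$, choose a finite-dimensional subcoalgebra $G\supseteq F$ and an integer $r\geq1$ with $G+S(G)\subseteq H_r$. Suppose that the largest tight subspace $F_0$ for $W=H_n$ is a right coideal, where $n\ge r$. Take $x\in F_0$ with $\varepsilon(x)=1$. Then $1=x_1S(x_2)\in F_0H_r$, so $H_{n-r}\subseteq F_0H_n$. Therefore
$$\mu(F,H_n)\ge\frac{\gamma(n-r)}{\dim F}.\tag{3.1}$$

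**Proposition 3.3.** *The zero ideal is good. Hence (3.1) holds for every nonzero finite-dimensional right coideal $F$ and all $n\geq r$.*

*Proof.* Let $I_m$ be the kernel of the iterated coproduct $H\to(H/\mathfrak n)^{\otimes m}$, and put $I=\bigcap_{m\geq1} I_m$. The ideals $I_m$ decrease, because $\varepsilon(\mathfrak n)=0$. We have $\Delta I\subseteq I_m\otimes H+H\otimes I_m$ for all $m$, so $I$ is a coideal. Since $S(\mathfrak n)=\mathfrak n$, also $S(I)=I$. Thus $I\subseteq\mathfrak n$ is a nilpotent Hopf ideal.

*Case $I=0$.* By Lemma 3.2, any largest tight subspace $F_0$ is stable under $f\mapsto f_1\nu(f_2)$ for each functional $\nu$ vanishing on $\mathfrak n$. It is therefore stable under convolution products of such functionals. These products separate the points of $H$, so $F_0$ is a right coideal. Thus (3.1) holds.

Suppose that a nonzero right ideal has reduced rank zero. It contains an element $x\ne0$ with $x\mathfrak n=0$, and $xs=0$ for some $s$ regular modulo $\mathfrak n$. Choose $F\ni x$, and enlarge $r$ so that $s\in H_r$. Let $\gamma'(n)$ be the dimension of the image of $H_n$ in $H/\mathfrak n$. Left multiplication by $x$ kills $\mathfrak n+sH_{n-r}$, so
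$$\gamma'(n)-\gamma'(n-r)\ge\dim xH_n\ge\mu(F,H_n)\ge\frac{\gamma'(n-r)}{\dim F}.$$
Then $\gamma'$ grows exponentially, a contradiction.

*General case.* The first case applies to $H/I$ and shows that $I$ is good. Since $\Delta(I^j)\subseteq I^j\otimes H+H\otimes I$, each $I^j/I^{j+1}$ is a right Hopf module over $H/I$. It is therefore free over $H/I$ [Mo, 1.9.4]. A nonzero right ideal of $H$ maps onto a nonzero submodule of some $I^j/I^{j+1}$, so it has positive reduced rank.

The last assertion follows from Lemma 3.2 with $J=0$. ∎

**Proof of Theorem C.** By subexponential growth, there are integers $n_\alpha\ge\alpha$ with
$$\gamma(n_\alpha+\alpha)/\gamma(n_\alpha-\alpha)\to1.$$
For $\alpha\ge r$, apply Lemma 3.1 to $F$ and $H_{n_\alpha}$, obtaining an $a_\alpha\times b_\alpha$ matrix. Put $Z_\alpha=H^{a_\alpha}$, and let $Y_\alpha$ be the span of the columns. Then $F\otimes Y_\alpha\to Z_\alpha$ is injective, and (3.1) gives
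$$\dim FY_\alpha=b_\alpha\dim F\ge a_\alpha\gamma(n_\alpha-r).$$
For any finite-dimensional $D$ and all large $\alpha$, we have $DFY_\alpha\subseteq(H_{n_\alpha+\alpha})^{\oplus a_\alpha}$. So $(FY_\alpha)$ is Følner. ∎

## 4. Faithful flatness

Let $A$ be a right coideal subalgebra. Let $\mathcal M_A^H$ be the category of right $A$-modules with a right $H$-coaction $m\mapsto m_0\otimes m_1$ such that $ma\mapsto m_0a_1\otimes m_1a_2$. Put $\overline M=M/MA^+$.

If $V$ is a right comodule and $M\in\mathcal M_A^H$, then $V\otimes M\in\mathcal M_A^H$, with $A$ acting on $M$ and with the tensor product coaction. In particular, $\overline{V\otimes A}=V$.

**Lemma 4.1.** *Let $U,V$ be finite-dimensional right comodules, and let $f:U\otimes A\to V\otimes A$ be a morphism in $\mathcal M_A^H$. Then $\ker\bar f=(1\otimes\varepsilon)(\ker f)$.*

*Proof.* For an $H$-module $Z$, let $f_Z=f\otimes_AZ:U\otimes Z\to V\otimes Z$. The map $\chi_U(u\otimes z)=u_0\otimes u_1z$ is a linear automorphism of $U\otimes Z$. Applying $\varepsilon$ to the factor $A$ in the colinearity identity for $f$ gives
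$$\chi_Vf_Z=(\bar f\otimes1)\chi_U.$$
Let $(W_\alpha)$ be Følner in $Z$. For a fixed finite-dimensional $D\ni1$, both $U\otimes W_\alpha$ and its image under $\chi_U$ lie in $U\otimes DW_\alpha$, with codimension $o(\dim W_\alpha)$. Hence
$$\frac{\dim f_Z(U\otimes W_\alpha)}{\dim W_\alpha}\longrightarrow\operatorname{rank}\bar f.\tag{4.1}$$
This holds for every morphism of this form.

Choose a finite-dimensional right coideal $A_0\subseteq A$ with $1\in A_0$ and $f(U\otimes1)\subseteq V\otimes A_0$. Choose $\eta>0$ with $\eta\dim V<1$. By subexponential growth, some power $F=A_0^n$ satisfies $\dim A_0F\le(1+\eta)\dim F$.

The space $K=\ker f\cap(U\otimes F)$ is a finite-dimensional subcomodule. Let $g:K\otimes A\to U\otimes A$ be multiplication. Then
$$\operatorname{im}\bar g\subseteq(1\otimes\varepsilon)(\ker f)\subseteq\ker\bar f.\tag{4.2}$$

Apply Theorem C to $F$, and put $W_\alpha=FY_\alpha$. The subspace $f(U\otimes F)\cap(V\otimes F)$ has codimension at most $\eta\dim V\dim F$ in $f(U\otimes F)$. Since $F\otimes Y_\alpha\to Z$ is injective and $Y_\alpha\subseteq W_\alpha$, we get
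$$\dim f_Z(U\otimes W_\alpha)\ge(\dim U\dim F-\dim K-\eta\dim V\dim F)\dim Y_\alpha,$$
$$\dim g_Z(K\otimes W_\alpha)\ge\dim K\dim Y_\alpha.$$
Add these inequalities, divide by $\dim W_\alpha$, and use (4.1). This gives
$$\operatorname{rank}\bar f+\operatorname{rank}\bar g\ge\dim U-\eta\dim V>\dim U-1.$$
The ranks are integers, so both inclusions in (4.2) are equalities. ∎

**Proof of Theorem B.** Write $M\in\mathcal M_A^H$ as $(V\otimes A)/L$, where $V$ is the comodule underlying $M$. Let $x\in L\cap(V\otimes A^+)$. Choose finite-dimensional subcomodules $U\subseteq L$ and $V'\subseteq V$ with $x\in U\subseteq V'\otimes A$, and let $f:U\otimes A\to V'\otimes A$ be multiplication.

We have $\bar f(x)=0$. By Lemma 4.1, $x\otimes1\in\ker f+U\otimes A^+$. Applying $f$ gives $x\in LA^+$. Thus $\operatorname{Tor}_1^A(M,k)=0$, and the functor $M\mapsto\overline M$ is exact on $\mathcal M_A^H$.

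For any right $A$-module $N$, make $N\otimes H$ an object of $\mathcal M_A^H$ using the action $(x\otimes h)a=xa_1\otimes ha_2$ and the coaction $1\otimes\Delta$. There is a natural map
$$\overline{N\otimes H}\longrightarrow N\otimes_AH,\qquad x\otimes h\mapsto x\otimes S(h).\tag{4.3}$$
It is bijective for $N=A$, because $S$ is bijective and $A\otimes H$ is free over $A$ on $1\otimes H$. Both functors are right exact and preserve direct sums, so (4.3) is always bijective. Hence $H$ is a flat left $A$-module. Applying this to $H^{\rm op}$, $H^{\rm cop}$ and $H^{\rm op,cop}$ gives the other flatness assertions.

Now let $A$ be a Hopf subalgebra. Then $A$ is simple in $\mathcal M_A^H$: a nonzero subobject contains some $x$ with $\varepsilon(x)=1$, and so contains $x_1S(x_2)=1$.

Let $0\ne M\in\mathcal M_A^H$, and choose a nonzero finite-dimensional subcomodule $V\subseteq M$. Give $V^*$ the dual coaction defined by $S^{-1}$. The canonical element of $V^*\otimes V$ is then coinvariant. It defines a nonzero morphism $A\to V^*\otimes M$, which is injective by simplicity. By exactness, $k=\overline A$ embeds in $V^*\otimes\overline M$, so $\overline M\ne0$. By (4.3), $H$ is a faithfully flat left $A$-module.

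It follows that $JH\cap A=J$ for each right ideal $J$ of $A$, so $A$ is right noetherian. By (R1), $A$ is noetherian and $S(A)=A$. Thus $A^{\rm op}$ is a Hopf subalgebra of $H^{\rm op}$, which gives faithful flatness on the right. ∎

## 5. The growth of Ext modules

**Lemma 5.1.** *An algebra with an exhaustive finite-dimensional filtration $\Phi_0\subseteq\Phi_1\subseteq\cdots$ and left noetherian associated graded ring is affine, is left noetherian, and has linear degree bounds.*

*Proof.* The positive part of the graded ring is a finitely generated left ideal. Lift homogeneous generators of this ideal. Then $\Phi_n$ lies in the span of products of an element of $\Phi_0$ with at most $n$ of the lifts. So the algebra is affine, and $\Phi$ is equivalent to a standard filtration up to a linear change of index.

Give a submodule $K$ of a free module of rank $b$ the induced filtration. Lift homogeneous generators of $\operatorname{gr}K$, and let $K'$ be their span. Induction on degree gives $K\cap\Phi_n^{\oplus b}\subseteq\Phi_nK'$. ∎

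For the rest of this section, $H$ has linear degree bounds. Fix $i\ge0$, a finitely generated module $M$, and a resolution $P_\bullet\to M$ by finitely generated free modules. Filter each $P_j$ using a basis, and let $M_n$ be the quotient filtration on $M$.

The right module $E=\operatorname{Ext}^i_H(M,H)$ is finitely generated. Choose a finite-dimensional generating subspace $E_0$, and put $E_n=E_0H_n$.

We also use a second resolution. Put
$$\Omega^j=M\otimes(H^+)^{\otimes j},\qquad\Omega^j_n=M_n\otimes(H_n^+)^{\otimes j}.$$
Splicing the exact sequences $0\to\Omega^{j+1}\to\Omega^j\otimes H\to\Omega^j\to0$ gives a resolution $B_\bullet\to M$ with
$$B_j=\Omega^j\otimes H\ \ (j<i),\qquad B_i=\Omega^i,\qquad B_j=0\ \ (j>i).$$
Fix a chain map $g:P_\bullet\to B_\bullet$ over the identity of $M$.

**Lemma 5.2.** *Every element of $E$ is the class of $\varphi g_i$ for some $H$-linear map $\varphi:\Omega^i\to H$ such that, for some $C$, we have $\varphi(\Omega^i_n)\subseteq H_{Cn}$ for all $n\ge1$.*

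*Proof.* Call a map of filtered spaces *tame* if, for some $C$, it sends the $n$th piece into the $Cn$th piece for all $n\geq1$. Give $K_j=\operatorname{coker}(P_{j+1}\to P_j)$ the quotient filtration. We construct tame $H$-linear maps $q_j:\Omega^j\to K_j$, starting with $q_0=\mathrm{id}_M$.

Choose a $k$-linear section $s:K_j\to P_j$ that preserves filtrations. Define an $H$-linear map $\Omega^j\otimes H\to P_j$ by $\omega\otimes1\mapsto sq_j(\omega)$. By (2.1), it is tame for the filtration $\Omega^j_n\otimes H_n$. It lifts $q_j$, so it restricts to a map $q_{j+1}:\Omega^{j+1}\to K_{j+1}\subseteq P_j$. Linear degree bounds show that $q_{j+1}$ is also tame for the quotient filtration on $K_{j+1}$.

By the comparison theorem, $q_ig_i$ differs from the projection $P_i\to K_i$ by a coboundary. A cocycle $P_i\to H$ induces a tame map $K_i\to H$. Take $\varphi$ to be its composite with $q_i$. ∎

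**Proposition 5.3.** *There are positive integers $C,r$ such that, for all $n\ge1$,*
$$\dim E_n\le\dim M_r\cdot\gamma(Cn)\left(\frac{\gamma(n+r)}{\gamma(n)}-1\right)^{i},\tag{5.1}$$
$$\dim E_n\le\dim M_{Cn}\cdot\left(\frac{\gamma(Cn)}{\gamma(n)}\right)^{i+1}.\tag{5.2}$$

*Proof.* We use tilings to move a large family of cocycles onto a module with few generators. We then count the values they can take on those generators.

Choose $r\geq1$ so that $g_i$ sends the basis of $P_i$ into $\Omega^i_r$. Fix $n$, and put $e=\dim E_n$ and $m=(c+1)n+r$. Apply Lemma 5.2 to a basis of $E_0$, and multiply the resulting maps on the right by elements of $H_n$. We obtain $H$-linear maps $\varphi_1,\dots,\varphi_e:\Omega^i\to H$ such that the classes $[\varphi_ag_i]$ form a basis of $E_n$ and
$$\varphi_a(\Omega^i_m)\subseteq H_{Cn}.\tag{5.3}$$
Here $C$ is independent of $n$, and we may assume $m\le Cn$.

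*Step 1: an endomorphism from a tiling.* Apply Theorem C to $F=H_n$, and put $W_\alpha=H_nY_\alpha\subseteq Z$. Since $H\otimes Z$ is free on $1\otimes Z$, we can define an $H$-linear endomorphism $\tau$ by
$$\tau(1\otimes hy)=h\cdot(1\otimes y)\qquad(h\in H_n,\ y\in Y_\alpha),$$
and by $\tau(1\otimes z)=1\otimes z$ for $z$ in a fixed complement of $\bigoplus_\alpha W_\alpha$. Then $(\varepsilon\otimes1)\tau=\varepsilon\otimes1$, so $\tau$ preserves $H^+\otimes Z$. By (2.1), $\tau(H_l\otimes Z)\subseteq H_{l+n}\otimes Z$ for all $l$.

For $l\ge n$, put
$$R_{\alpha,l}=\big(H_l\cdot(1\otimes Y_\alpha)\big)\cap(H^+\otimes Z)\subseteq H_l^+\otimes Z.$$
The map $\varepsilon\otimes1$ sends $H_l\cdot(1\otimes Y_\alpha)$ onto a space containing $W_\alpha$. Hence
$$\dim R_{\alpha,l}\le(\gamma(l)-\gamma(n))\dim Y_\alpha.\tag{5.4}$$
Also $H_sR_{\alpha,l}\subseteq R_{\alpha,l+s}$. By (2.1),
$$\tau(H_r^+\otimes z)\subseteq R_{\alpha,n+r}\quad\text{whenever }S(H_r)z\subseteq W_\alpha.\tag{5.5}$$

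*Step 2: a chain map.* Let $\beta:H\otimes Z\to Z\otimes H$ be the module isomorphism sending $1\otimes z$ to $z\otimes1$. Explicitly,
$$\beta(h\otimes z)=h_1S(h_3)z\otimes h_2,\qquad\beta^{-1}(z\otimes h)=h_2\otimes h_3S^{-1}(h_1)z.$$
It satisfies $(1\otimes\varepsilon)\beta=\varepsilon\otimes1$. It maps $H_l\otimes Z$ onto $Z\otimes H_l$, and $H_l^+\otimes Z$ onto $Z\otimes H_l^+$.

Put $\mathbf Z=Z^{\otimes(i+1)}$. Moving the factors $H^+$ and $H$ to the right with $\beta$ gives module isomorphisms
$$\Gamma_j:B_j\otimes\mathbf Z\to M\otimes Z\otimes(H^+\otimes Z)^{\otimes j}\otimes(H\otimes Z)\otimes Z^{\otimes(i-j-1)}\quad(j<i),$$
$$\Gamma_i:\Omega^i\otimes\mathbf Z\to M\otimes Z\otimes(H^+\otimes Z)^{\otimes i}.$$
On the right-hand sides, the differentials are still given by $\varepsilon$ and the inclusion $H^+\subseteq H$. Apply $\tau$ to each factor in parentheses, and transport back by $\Gamma_j^{-1}$. This defines a chain endomorphism $t$ of $B_\bullet\otimes\mathbf Z$ over the identity of $M\otimes\mathbf Z$.

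Make $\operatorname{End}_k\mathbf Z$ a module by $h\triangleright L=h_1LS(h_2)$. For each $x\in B_j$, the space $t(x\otimes\mathbf Z)$ lies in $X\otimes\mathbf Z$ for some finite-dimensional $X\subseteq B_j$. So $t$ corresponds to an $H$-linear chain map
$$t^\sharp:B_\bullet\to B_\bullet\otimes\operatorname{End}_k\mathbf Z$$
over the map $x\mapsto x\otimes\mathrm{id}$ on $M$. The chain maps $t^\sharp g$ and $g\otimes\mathrm{id}$ are homotopic, by the comparison theorem. Since $B_{i+1}=0$,
$$t_i^\sharp g_i-g_i\otimes\mathrm{id}\quad\text{is a coboundary}.\tag{5.6}$$

*Step 3: few generators.* Put $D'=(H_rS(H_r))^i$ and $D=S(H_r)D'$. The spaces
$$\mathbf W_\alpha=(W_\alpha^D)^{\otimes(i+1)}$$
form a Følner sequence in $\mathbf Z$, with $\dim\mathbf W_\alpha\sim(\gamma(n)\dim Y_\alpha)^{i+1}$.

When $\Gamma_i$ is applied to $\Omega_r^i\otimes\mathbf W_\alpha$, each factor $Z$ is multiplied by elements of $D'$. So (5.5) gives
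$$\Gamma_it_i(\Omega_r^i\otimes\mathbf W_\alpha)\subseteq T'_\alpha:=M_r\otimes H_nY_\alpha\otimes R_{\alpha,n+r}^{\otimes i}.$$
The identity
$$x\otimes hy\otimes x'=h_2\cdot\big(S^{-1}(h_1)x\otimes y\otimes S(h_3)x'\big)$$
shows that $T'_\alpha$ lies in the submodule generated by
$$T''_\alpha:=M_m\otimes Y_\alpha\otimes R_{\alpha,m}^{\otimes i}.$$
Let $T_\alpha$ be either $\Gamma_i^{-1}T'_\alpha$ or $\Gamma_i^{-1}T''_\alpha$. In both cases,
$$T_\alpha\subseteq\Omega^i_m\otimes\mathbf Z,\qquad t_i(\Omega_r^i\otimes\mathbf W_\alpha)\subseteq H\cdot T_\alpha.\tag{5.7}$$

*Step 4: counting.* We claim that
$$e\le\gamma(Cn)\,\liminf_\alpha\frac{\dim T_\alpha}{\dim\mathbf W_\alpha}.\tag{5.8}$$

For any module $X$, put $u(h\otimes x)=h_1\otimes S(h_2)x$. This is an isomorphism from $H\otimes X$ with the diagonal action to $H\otimes X$ with the action on the first factor only. For $\lambda=(\lambda_a)\in(\mathbf Z^*)^e$, define an $H$-linear map
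$$\Theta_\lambda=\sum_a(1\otimes\lambda_a)\,u\,(\varphi_a\otimes1):\ \Omega^i\otimes\mathbf Z\to H.$$
By (5.3) and (5.7), $\Theta_\lambda(T_\alpha)\subseteq H_{Cn}$.

For each $a$ and each basis element $p$ of $P_i$, write
$$(\varphi_a\otimes1)t_i^\sharp g_i(p)=\sum h\otimes L\in H\otimes\operatorname{End}_k\mathbf Z,$$
suppressing the dependence of the terms on $a$ and $p$. Choose a finite-dimensional subcoalgebra $G$ containing $1$ and all these elements $h$. It does not depend on $\alpha$. Put $\mathbf W_\alpha^\circ=\{z:S^2(G)z\subseteq\mathbf W_\alpha\}$, so that $\dim\mathbf W_\alpha^\circ\sim\dim\mathbf W_\alpha$.

Suppose that $\Theta_\lambda$ vanishes on $T_\alpha$. We show that every $\lambda_a$ vanishes on $\mathbf W_\alpha^\circ$. By (5.7), $\Theta_\lambda t_i(g_i(p)\otimes w)=0$ for all $w\in\mathbf W_\alpha$. That is,
$$\sum_a\sum h_1\,\lambda_a\big(S(h_2)Lw\big)=0.\tag{5.9}$$

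Let $z\in\mathbf W_\alpha^\circ$, and choose a basis $(v^s)$ of $G$ with dual basis $(\nu^s)$. In (5.9), put $w=S^2(v^s)z$ and apply $(1\otimes\nu^s)\Delta$. Summing over $s$ gives
$$\sum_a\sum h_1\,\lambda_a\big(S(h_3)LS^2(h_2)z\big)=0.\tag{5.10}$$

Now consider the cocycles
$$\psi_a=u(\varphi_a\otimes1)t_i^\sharp g_i\in\operatorname{Hom}_H(P_i,H)\otimes\operatorname{End}_k\mathbf Z.$$
Since $\mathrm{id}$ is invariant, $u(h\otimes\mathrm{id})=h\otimes\mathrm{id}$. By (5.6), the class of $\psi_a$ in $E\otimes\operatorname{End}_k\mathbf Z$ is therefore $[\varphi_ag_i]\otimes\mathrm{id}$. On basis elements,
$$\psi_a(p)=\sum h_1\otimes\big(S(h_2)\triangleright L\big)=\sum h_1\otimes S(h_3)LS^2(h_2).$$

Apply the functional $L\mapsto\lambda_a(Lz)$ to the second factor of $\psi_a$, and sum over $a$. The resulting cocycle has class $\sum_a\lambda_a(z)[\varphi_ag_i]$. By (5.10), this cocycle is zero. The classes $[\varphi_ag_i]$ are independent, so $\lambda_a(z)=0$ for every $a$.

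Thus the kernel of the linear map
$$(\mathbf Z^*)^e\to\operatorname{Hom}_k(T_\alpha,H_{Cn}),\qquad\lambda\mapsto\Theta_\lambda|_{T_\alpha},$$
has codimension at least $e\dim\mathbf W_\alpha^\circ$. This proves (5.8).

Finally, substitute (5.4) into (5.8). The choice $T'_\alpha$ gives (5.1), and the choice $T''_\alpha$ gives (5.2). ∎

## 6. Proof of Theorem A

By Lemma 5.1, (R1) and (R2), $H$ is affine and noetherian and has linear degree bounds. So Proposition 5.3 applies. We have $\gamma(n)\le n^{d+o(1)}$.

**Part (1).** For large $n$, consider the ratios $\gamma(n+(j+1)r)/\gamma(n+jr)$ with $0\le j<\lfloor n/r\rfloor$. Their product is at most $\gamma(2n)$. Hence some $n'\in[n,2n]$ satisfies
$$\gamma(n'+r)/\gamma(n')\le1+O(\log n/n).$$
By (5.1), $\dim E_n\le\dim E_{n'}\le n^{d-i+o(1)}$. So $E=0$ if $i>d$, and otherwise $\operatorname{GKdim}E\le d-i$.

For the other bound, assume $C\ge2$ and fix $\theta>0$. Consider the numbers $n'=C^jn\le n^{1+\theta}$ with $j\geq0$. There are at least $\theta\log_Cn$ of them, and the product of the ratios $\gamma(Cn')/\gamma(n')$ is at most $\gamma(Cn^{1+\theta})$. So one of these ratios is bounded by a constant independent of $n$. By (5.2), there is a constant $C_\theta$ such that, for large $n$,
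$$\dim E_n\le C_\theta\dim M_{\lceil Cn^{1+\theta}\rceil}.\tag{6.1}$$
Letting $\theta\to0$ gives $\operatorname{GKdim}E\le\operatorname{GKdim}M$.

**Part (2).** By part (1) and Baer's criterion, $H$ has left injective dimension at most $d$. Taking $M=k$ in (6.1) shows that
$$e_i:=\dim\operatorname{Ext}^i_H(k,H)<\infty\quad\text{for all }i.$$
Since $S$ is an anti-automorphism preserving $\varepsilon$, the same statements hold on the right, with the same numbers $e_i$.

We now use the argument of [BZ, Lemma 3.2]. The functor $\operatorname{Hom}_k(M,-)$ is exact and is right adjoint to the exact functor $-\otimes M$. So it preserves injectives, and
$$\operatorname{Ext}^j_H(M,H)\cong\operatorname{Ext}^j_H(k,\operatorname{Hom}_k(M,H)).\tag{6.2}$$
If $M$ is finite-dimensional, then $\operatorname{Hom}_k(M,H)\cong H\otimes M^*$ is free, and (6.2) has dimension $e_j\dim M$. The same holds for right modules.

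Finite injective dimension gives the bounded biduality spectral sequence
$$\mathcal E_2^{p,-q}=\operatorname{Ext}^p_{H^{\rm op}}\big(\operatorname{Ext}^q_H(k,H),H\big),$$
which converges to $k$ in total degree zero [Le, §2]. The term $\mathcal E_2^{p,-q}$ has dimension $e_pe_q$. Since the limit is nonzero, some $e_i$ is nonzero.

Let $a$ and $b$ be the least and greatest $i$ with $e_i\ne0$. The corner term $\mathcal E_2^{b,-a}$ is nonzero and survives to the limit, so $a=b$. It is then the only nonzero term, and so $e_a=1$.

It remains to show that $\operatorname{injdim}H=a$. The functors $\operatorname{Ext}^j_H(k,-)$ commute with direct sums, so for $j>a$ they vanish on projective modules. By induction, they vanish on all modules of finite projective dimension.

For any $M$, the module $\operatorname{Hom}_k(M,H)$ has finite injective dimension. Over a noetherian ring of finite injective dimension on both sides, every such module has finite projective dimension [EJ, Theorem 9.1.10]. By (6.2), $\operatorname{Ext}^j_H(M,H)=0$ for $j>a$. Hence $H$ is AS-Gorenstein of injective dimension $a\le d$. ∎

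**Corollary 6.1.** *Over any field, the following Hopf algebras are AS-Gorenstein.*

1. *Every noetherian Hopf algebra of finite GK dimension whose underlying algebra has a locally finite $\mathbb N$-grading.*
2. *Every bosonization $R\#k\Lambda$, where $\Lambda$ is a finitely generated abelian group and $R$ is a noetherian connected graded Hopf algebra of finite GK dimension in the category of Yetter–Drinfeld modules over $\Lambda$.*

*Proof.* For (1), filter by degree.

For (2), write $\Lambda=\Lambda_0\times\mathbb Z^s$ with $\Lambda_0$ finite. Filter $R\#k\Lambda$ by the degree in $R$ plus the word length in $\mathbb Z^s$. The pieces are finite-dimensional and grow polynomially. The associated graded ring is a quotient of an iterated skew polynomial ring in $2s$ variables over $R\#k\Lambda_0$, so it is noetherian. Apply Theorem A. ∎

Part (2) includes the bosonizations of all noetherian Nichols algebras of finite GK dimension over such groups, without using any classification.
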